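\documentclass[11pt]{article}
\usepackage{amsmath,amsfonts,amssymb,latexsym,mathrsfs}
\renewcommand{\P}{{\mathbb P}}
\newcommand{\E}{{\mathbb E}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\Var}{\mathop{\rm Var}}
\newcommand{\cA}{{\mathcal A}}
\newcommand{\cC}{{\mathcal C}}
\newcommand{\cH}{{\mathcal H}}
\newcommand{\cK}{{\mathcal K}}
\newcommand{\cL}{{\mathcal L}}
\newcommand{\cM}{{\mathcal M}}
\newcommand{\cQ}{{\mathcal Q}}
\newcommand{\cS}{{\mathcal S}}
\newcommand{\sS}{{\mathscr S}}
\newcommand{\fh}{{\mathfrak h}}
\newcommand{\fb}{{\mathfrak b}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\pf}{\noindent{\bf Proof}\quad}
\newcommand{\qed}{\hfill$\Box$\medskip}
\newtheorem{thm}{Theorem}
\newtheorem{lem}{Lemma}[section]
\newtheorem{prop}{Proposition}
\newtheorem{Definition}{Definition}
\newtheorem{rem}{Remark}
\numberwithin{equation}{section}

\begin{document}
\title{Vanishing Viscosity, Monotonicity and the KPZ Fixed Point}
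\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We consider the Kardar-Parisi-Zhang (KPZ) equation with Brownian initial profile, in which the Laplacian is replaced by the generator of any symmetric L\'evy process with finite mean, and the noise is the one that keeps Brownian motion invariant. We prove that if a viscosity is added and then sent to zero, the solution converges to a Markov process, with an error linear in the viscosity. The space-time law is monotone in the dissipation, in the sense of the Sudakov-Fernique inequality. The proofs use attractiveness and convexity instead of exact formulas. With no dissipation, this constructs the stationary KPZ fixed point and shows that the KPZ equation decreases to it in convex order. With dissipation $(-\Delta)^{\alpha/2}$ and $1<\alpha<3/2$ the equation is supercritical, and we obtain a canonical non-Gaussian solution whose small scale limit is the KPZ fixed point. At $\alpha=3/2$ we obtain a line of scale invariant processes that ends at the KPZ fixed point.
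\end{abstract}

\section{Introduction}

A one-dimensional random interface is placed in the KPZ universality class when, at time $t$, its height fluctuates by $t^{1/3}$ and is correlated over distances $t^{2/3}$. The name comes from the equation \cite{KPZ}
\begin{equation}\label{KPZeq}
\partial_t h=\nu\,\partial_x^2h+\tfrac12(\partial_xh)^2+\sqrt{2\nu}\,\xi\,,
\end{equation}
where $\xi$ is space-time white noise. Brownian motion is an invariant profile for every viscosity $\nu>0$, and the only effect of zooming out with the above exponents is to decrease $\nu$. The KPZ fixed point is the process at the end of this flow \cite{CoQuRe}. It was built by Matetski, Quastel and Remenik \cite{MaQuRe}, and in variational form by Dauvergne, Ortmann and Vir\'ag \cite{DaOrVi}. Convergence of \eqref{KPZeq} to it is due to Quastel and Sarkar \cite{QuSa}, Vir\'ag \cite{Vi} and Wu \cite{Wu}. Each of these arguments passes through an exactly solvable model. They do not give a direct reason for the limit $\nu\to0$ to exist, and they do not say how the law varies with $\nu$.
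\newline

The same difficulty appears when $\partial_x^2$ is replaced by $-(-\Delta)^{\alpha/2}$ and the noise is adjusted to keep Brownian motion invariant. This fractional equation was studied by Gubinelli and Jara \cite{GuJa}, and it arises from particle systems with long jumps \cite{Se,GoJa2,CaCaGrOc}. For $\alpha>1$, compactness produces stationary solutions along subsequences \cite{GuJa}. Uniqueness was proved by Gubinelli and Perkowski \cite{GuPe2} in the subcritical range $\alpha>3/2$, and Gr\"afner, Perkowski and Popat \cite{GrPePo} extended the method to critical equations. For $\alpha<3/2$ the nonlinearity dominates the dissipation at small scales. The equation is then supercritical, and theories that perturb around the linear equation, such as regularity structures \cite{Ha}, do not apply. We know of no earlier result in this range showing that a regularization converges to a non-Gaussian limit without passing to subsequences.
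\newline

The coupling method offers a route that avoids formulas. Bal\'azs, Quastel and Sepp\"al\"ainen \cite{BaQuSe} used it to obtain the exponents of \eqref{KPZeq}. Pimentel \cite{Pi} derived the local and long time Brownian behaviour of the KPZ fixed point from attractiveness and the invariance of drifted Brownian motion; see \cite{SaVi,DuSo} for later developments. In this article the same two properties, together with convexity, are used to construct the process itself. We prove that the vanishing viscosity limit exists for every L\'evy dissipation with finite mean (Theorem \ref{Main}). This covers the supercritical fractional equation (Theorem \ref{Fractional}). We also prove a comparison theorem for the resulting family (Theorem \ref{Comparison}), which shows that the flow from the KPZ equation to its fixed point is monotone (Theorem \ref{Monotone}).
\newline

The mechanism can be described formally in a few lines. Let $p_s$ be the derivative of $h_t(0)$ with respect to the profile at time $s<t$. It is a probability density (the polymer). Let $q_s\geq0$ be the response of the slope at time $s$ to a tilt $\theta x$ of the initial profile (the density of second class particles). Changing $\nu$ changes the generator by a symmetric operator. The derivative of an expectation in $\nu$ is therefore a Dirichlet form, and it is controlled by $\int_0^t\E\la p_s,q_s\ra\,ds$. On the other hand, the tilt raises the mean height by $\theta^2t/2$, and differentiating twice in $\theta$ gives
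$$\int_0^t\E\la p_s,q_s^2\ra\,ds=t\,.$$
By the Cauchy-Schwarz inequality, the first integral is at most $t$, whatever the dissipation. We carry this out on a chain of Brownian queues, where all derivatives are classical.

Several ingredients come from earlier work. Comparing generators that share an invariant measure is the approach of Quastel and Valk\'o \cite{QuVa} and of \cite{QuSa}. The queues generalize those of O'Connell and Yor \cite{OcYo}. Their polymer measures and convexity were used by Landon, Noack and Sosoe \cite{LaNoSo} to obtain fluctuation exponents. At positive viscosity we adapt the theory of energy solutions \cite{GoJa1,GuJa,GuPe1,GuPe2,GrPePo,DiGuPe}, and we include the proofs that we need.

\section{Main Results}\label{results}

\subsection{The KPZ Equation with L\'evy Dissipation}
Let $\cK$ be the cone of functions
$$\psi(p)=\nu p^2+\int(1-\cos pz)\,\mu(dz)\,,\qquad \nu\geq0\,,\quad \int (z^2\wedge|z|)\,\mu(dz)<\infty\,.$$
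These are the exponents of symmetric L\'evy processes with finite mean. They satisfy $\psi(p)\leq C(1+p^2)$ and $\int_{-1}^1\psi(p)p^{-2}dp<\infty$. We call $\psi$ \emph{viscous} if $\nu>0$. The cone contains $0$, and it contains $\gamma|p|^\alpha$ for $\gamma>0$ and $1<\alpha\leq2$. We write $\psi_n\to\psi$ if the convergence is pointwise and all the $\psi_n$ lie below one element of $\cK$.

With $D=-i\partial_x$, we study
\begin{equation}\label{Eq}
\partial_th=-\psi(D)h+\tfrac12(\partial_xh)^2+\sqrt{2\psi(D)}\,|D|^{-1}\xi\,,
\end{equation}
where $h_0$ is a standard two-sided Brownian motion with $h_0(0)=0$. For $\psi=\nu p^2$ this is \eqref{KPZeq}. The 1:2:3 scaling acts by
\begin{equation}\label{Scaling}
h_t(x)\mapsto L^{-1/2}h_{L^{3/2}t}(Lx)\,,\qquad \psi(p)\mapsto L^{3/2}\psi(p/L)\,.
\end{equation}

Let $u_t=\partial_xh_t$, let $\rho_\epsilon$ be the centred Gaussian density of variance $\epsilon^2$, and let $\|\cdot\|$ denote the $L^2$ norm. For $\phi$ in the Schwartz space $\sS$ put
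$$\cQ_\epsilon(\phi;u)=\frac12\int\phi(x)\left((u*\rho_\epsilon)(x)^2-\|\rho_\epsilon\|^2\right)dx\,,\qquad A^\epsilon_t(\phi)=\int_0^t\cQ_\epsilon(\phi;u_s)\,ds\,.$$
When $u$ is white noise, $\la\psi(D)\phi,h\ra$ is a Wiener integral against $u$, since $\psi\hat\phi/p\in L^2$. We use the notion of solution from \cite{GoJa1,GuJa,GuPe1}.

\begin{Definition}\label{Energy}
An energy solution of \eqref{Eq} is a continuous $\sS'$-valued process $h$, started as above, with the following properties for all $\phi\in\sS$.
\begin{itemize}
\item[(i)] For each $t$, $u_t$ is a standard white noise.
\item[(ii)] $A^\epsilon_t(\phi)\to A_t(\phi)$ in $L^2$ as $\epsilon\to0$. For some $\eta>0$ we have $\E|A_t(\phi)-A_s(\phi)|^2\leq C_\phi|t-s|^{1+\eta}$ when $|t-s|\leq1$.
\item[(iii)] In the filtration of $h$, the process
$$M_t(\phi):=\la\phi,h_t-h_0\ra+\int_0^t\la\psi(D)\phi,h_s\ra\,ds-A_t(\phi)$$
is a Brownian motion with variance $2t\la\phi,\psi(D)|D|^{-2}\phi\ra$.
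\item[(iv)] If $\int\phi=0$ and $T>0$, then (iii) holds for $h_{T-t}$, in the filtration of $u_{T-t}$, with $A_t$ replaced by $A_{T-t}-A_T$.
\end{itemize}
\end{Definition}

\begin{prop}\label{Viscous}
If $\psi$ is viscous, then \eqref{Eq} has an energy solution. It is unique in law, and $u$ is a stationary Markov process.
\end{prop}

For $\psi=p^2/2$ the energy solution is $\cH(t,x)+t/24$, where $\cH$ is the Cole-Hopf solution of \eqref{KPZeq} with $\nu=1/2$ (Theorem 2.10 and Remark 2.12 in \cite{GuPe1}). For other viscous $\psi$, Proposition \ref{Viscous} is a variant of known results.

\subsection{Vanishing Viscosity and the Fractional Equation}
Fix times $t_1,\dots,t_m\geq0$ and probability densities $\phi_1,\dots,\phi_m\in C_c^\infty(\R)$, and set $Y_i=\la\phi_i,h_{t_i}\ra$. We call $F\in C^2(\R^m)$ \emph{admissible} if it has bounded second derivatives and is unchanged when the same constant is added to all its arguments. We write $\E^\psi F$ for the expectation of $F(Y_1,\dots,Y_m)$ under the exponent $\psi$.

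The stationary KPZ fixed point is $\fh_t(x)=\max_z\{\fb(z)+\cL(z,0;x,t)\}$. Here $\cL$ is the directed landscape \cite{DaOrVi}, and $\fb$ is an independent two-sided Brownian motion with diffusion coefficient $2$.

\begin{thm}\label{Main}
Let $\psi\in\cK$. As $\nu\downarrow0$, the energy solution with exponent $\psi+\nu p^2$ converges in finite dimensional distributions to a process $h^\psi$. For admissible $F$ and all $\nu>0$,
\begin{equation}\label{Rate}
\left|\E^{\psi+\nu p^2}F-\E^\psi F\right|\leq\nu\sum_{t_i<t_k}(t_k-t_i)\,\|\phi_i\|_\infty\,\|\partial_i\partial_kF\|_\infty\,.
\end{equation}
Furthermore:
\begin{itemize}
\item[(a)] $\partial_xh^\psi$ is a stationary Markov process with white noise marginals.
\item[(b)] The finite dimensional distributions of $h^\psi$ are continuous in $\psi$, and they transform according to \eqref{Scaling}.
\item[(c)] If $\psi(p)\geq\gamma|p|^\alpha$ for some $\gamma>0$ and $1<\alpha\leq2$, then $h^\psi$ has a version that is an energy solution of \eqref{Eq}.
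\item[(d)] For $\psi=0$, the process $h^0_t(x)$ has the law of $\fh_{t/2}(x/2)$.
\end{itemize}
\end{thm}

For viscous $\psi$, (c) and Proposition \ref{Viscous} show that $h^\psi$ is the energy solution, so the notation $\E^\psi$ is consistent. Exact solvability enters only in (d), which identifies the limit. In particular, the existence of the long time limit of the stationary KPZ equation is obtained without it.

\begin{thm}\label{Fractional}
Let $\psi=\gamma|p|^\alpha$ with $\gamma>0$ and $1<\alpha\leq2$, and rescale $h^\psi$ by \eqref{Scaling}.
\begin{itemize}
\item[(a)] If $\alpha<3/2$, the rescaled process converges to $h^0$ as $L\to0$. In particular $h^\psi$ is not Gaussian.
\item[(b)] If $\alpha=3/2$, the law of $h^\psi$ is invariant under \eqref{Scaling}. These laws are distinct for distinct $\gamma\geq0$, and they converge to that of $h^0$ as $\gamma\to0$.
\item[(c)] If $\alpha>3/2$, the rescaled process converges to $h^0$ as $L\to\infty$.
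\end{itemize}
\end{thm}

Thus the KPZ fixed point plays for the supercritical equation the role that the linear equation plays for the subcritical one: it describes the small scales. By (b), it is also not isolated among scale invariant Markov evolutions that preserve Brownian motion.

\begin{rem}
For $\alpha<3/2$, Theorem \ref{Main} is a selection principle. By part (b) of that theorem, every viscous regularization $\psi_n\to\psi$ within $\cK$ selects the same energy solution. We do not prove that all energy solutions coincide, and we only treat Brownian initial profiles.
\end{rem}

\subsection{Comparison and Monotone Long Time Behaviour}
Let $\Gamma_{ik}(\psi)=\E^\psi(Y_i-Y_k)^2$. The next result has the form of the Sudakov-Fernique inequality and of its quantitative version \cite{Ch}, although the fields here are not Gaussian.

\begin{thm}\label{Comparison}
Suppose that $\psi$ and $\psi'-\psi$ belong to $\cK$, and let $F$ be admissible. If $\partial_i\partial_kF\leq0$ whenever $t_i\neq t_k$, then
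\begin{equation}\label{Slepian}
\E^\psi F\leq\E^{\psi'}F\,.
\end{equation}
Without any sign condition,
\begin{equation}\label{TwoPoint}
\left|\E^{\psi'}F-\E^\psi F\right|\leq\frac12\sum_{t_i<t_k}\|\partial_i\partial_kF\|_\infty\left(\Gamma_{ik}(\psi')-\Gamma_{ik}(\psi)\right)\,.
\end{equation}
Both statements remain true when the $\phi_i$ are point masses.
\end{thm}

By \eqref{TwoPoint}, all multi-time statistics converge at least as fast as the two-point function does. To state the consequences for the KPZ equation, recall from \cite{BaQuSe} that
\begin{equation}\label{BQS}
\Var\cH(t,x)=\int|x-y|\,S_t(dy)
\end{equation}
for a symmetric probability measure $S_t$, the space-time covariance of the slope. The bulk diffusivity is $\mathsf D(t)=t^{-1}\int y^2S_t(dy)$. It is proved in \cite{BaQuSe} that $\Var\cH(t,0)$ and $\mathsf D(t)$ are of order $t^{2/3}$ and $t^{1/3}$ for large $t$.

\begin{thm}\label{Monotone}
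For every $x\in\R$ and every convex $g:\R\to\R$, the function
$$t\mapsto\E\,g\left(t^{-1/3}\left(\cH(t,t^{2/3}x)+t/24\right)\right)$$
is nonincreasing, and it is bounded below by $\E\,g(h^0_1(x))$. Moreover, for all $t>0$,
$$c_1t^{2/3}\leq\Var\cH(t,0)\leq c_1t^{2/3}+t^{1/2}\qquad\mbox{and}\qquad c_2t^{1/3}\leq \mathsf D(t)\leq c_2t^{1/3}+1\,,$$
where $c_1=\Var h^0_1(0)$ and $c_2=\int\left(\Var h^0_1(x)-|x|\right)dx$.
\end{thm}

Up to normalization, $c_1$ is the variance of the Baik-Rains law and $c_2$ is the second moment of the scaling function of Pr\"ahofer and Spohn \cite{PrSp}. The one-point limit law of $\cH$ was found from exact formulas in \cite{BoCoFeVe}.

\section{Attractiveness, Comparison and Convexity}\label{Chain}

\subsection{A Brownian Queue}
Fix $\beta\in(0,1)$ and let $V'(z)=(1+\beta/2)z-(\beta/2)\sqrt{1+z^2}$. Then $1\leq V''\leq1+\beta$, and $\omega:=-V'''$ is positive, bounded and Lipschitz. Let $m(\theta)$ be the mean of the probability density proportional to $e^{-V(z)-\theta z}$. Put $m=m(0)$, $\sigma^2=-m'(0)$ and $\kappa=m''(0)$, and let $\bar\omega$ be the mean of $\omega$ under this density at $\theta=0$.

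Let $\cC$ be the space of continuous functions with $\sup_x|f(x)|/(1+|x|)<\infty$. For $f,B\in\cC$ consider
\begin{equation}\label{Queue}
dg=-V'(g-f)\,dx+dB\,,\qquad x\in\R\,.
\end{equation}
Two solutions approach each other at exponential rate at least $1$. Hence there is exactly one solution $g=Q(f,B)$ in $\cC$, the limit of solutions started further and further to the left. The map $Q$ commutes with adding constants to $f$.

Write $\zeta=g-f$ and $a=V''(\zeta)$. Linearizing \eqref{Queue}, the derivative of $Q$ in the direction $K$ is
$$JK(x)=\int_{-\infty}^xa(y)\,e^{-\int_y^xa}\,K(y)\,dy\,.$$
Thus $J$ is a Markov kernel, whose jumps are to the left and have mean at most $1$. If $K'=q$, integration by parts gives
\begin{equation}\label{w}
w(x):=(K-JK)(x)=\int_{-\infty}^xe^{-\int_y^xa}\,q(y)\,dy\,,\qquad (JK)'=aw=:J^\circ q\,.
\end{equation}
The operator $J^\circ$ preserves positivity, which is attractiveness. For bounded $q$, the second derivative of $Q$ in the direction $K$ is
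\begin{equation}\label{Second}
\int_{-\infty}^xe^{-\int_y^xa}\,\omega(\zeta(y))\,w(y)^2\,dy\geq0\,,
\end{equation}
which is convexity. Finally, if $k\in L^2$ is added to $f'$ or to $B'$, then $\zeta(x)$ changes by at most
\begin{equation}\label{CM}
\int_{-\infty}^xe^{-(x-y)}|k(y)|\,dy\,.
\end{equation}

\begin{prop}[Burke Property]\label{Burke}
Let $f$ be a Brownian motion with drift $\theta$, and let $B$ be an independent standard Brownian motion. Then $\zeta$ is stationary with mean $m(\theta)$, and $g$ has the increments of a Brownian motion with drift $\theta$.

If $\theta=0$, then $f=\hat Q(g,\hat B)$, where $\hat B$ is a Brownian motion independent of the increments of $g$, and $\hat Q$ is $Q$ conjugated by $f\mapsto-f(-\,\cdot)$. The derivative of $\hat Q$ in $g$ is the adjoint of $J^\circ$.
\end{prop}

\pf Replacing $V(z)$ by $V(z)+\theta z$ reduces the first claim to $\theta=0$. The processes $X=(B-f)/\sqrt2$ and $Z=(B+f)/\sqrt2$ are independent Brownian motions, and $d\zeta=-V'(\zeta)dx+\sqrt2\,dX$. So $\zeta$ is a stationary reversible diffusion with density proportional to $e^{-V}$, and it is independent of $Z$.

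Define $\hat X$ by $\sqrt2\,d\hat X=d\zeta-V'(\zeta)dx$. By reversibility it is a Brownian motion. Substituting,
$$dg=(dZ+d\hat X)/\sqrt2\,,\qquad df=-V'(\zeta)\,dx+d\hat B\,,\qquad \hat B:=(Z-\hat X)/\sqrt2\,.$$
This gives the independence. After reflection, the equation for $f$ is \eqref{Queue} with input $-g(-\,\cdot)$. Its linearization is $K\mapsto\int_x^\infty a(y)e^{-\int_x^ya}K(y)\,dy$, whose adjoint is $J^\circ$.
\qed

\subsection{Interpolation}
For a viscous $\Psi\in\cK$, let $P$ be convolution with the probability density whose Fourier transform is $e^{-\Psi}$. Let $\eta$ be the stationary centred Gaussian field with spectral density $(1-e^{-2\Psi})/p^2$, which has a version in $\cC$. The map $g\mapsto Pg+\eta$ is the time one map of \eqref{Eq} with exponent $\Psi$ and no nonlinearity.

If $g$ is a Brownian motion with drift, then so is $f=Pg+\eta$, up to an additive constant. In the driftless case, a computation of spectral densities shows that $\hat\eta=g-Pf$ is a copy of $\eta$, independent of the increments of $f$.

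Starting from a standard Brownian motion $f_0$, and using independent noises, define
\begin{equation}\label{DefChain}
g_j=Q(f_{j-1},B_j)\,,\qquad f_j=Pg_j+\eta_j\,.
\end{equation}
We attach the index $j$ to $\zeta,a,J,J^\circ$ in the $j$-th queue. By Proposition \ref{Burke} and induction, the chain can also be generated from the pair $(g_j,f_j)$. One runs it forwards from $f_j$ with the noises $B,\eta$, and backwards from $g_j$ with the noises $\hat B,\hat\eta$. All these noises are independent of that pair, taken modulo a common constant.

In this section let $Y_i=\la\phi_i,f_{n_i}\ra$ for integers $n_i\geq0$. If $n_i<j\leq n_k$, the gradient of $Y_i$ in $g_j$ and the gradient of $Y_k$ in $f_j$ are, respectively,
$$q^i_j=J_j^\circ PJ^\circ_{j-1}\cdots PJ^\circ_{n_i+1}\phi_i\,,\qquad \pi^k_j=J_{j+1}^*P\cdots J^*_{n_k}P\phi_k\,.$$
Both are probability densities.

\begin{prop}[Interpolation]\label{Interpolation}
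Let $\Theta\in\cK$ and run the chain with exponent $\Psi+s\Theta$, $s\in[0,1]$. Let $k_s$ be the function with Fourier transform $\Theta e^{-\Psi-s\Theta}/p^2$. Then $k_s\geq0$, and for admissible $F$,
$$\frac{d}{ds}\E F(Y)=-\sum_{n_i<n_k}\E\left[\partial_i\partial_kF(Y)\,C_{ik}\right]\,,\qquad C_{ik}:=\sum_{j=n_i+1}^{n_k}\la q^i_j,k_s*\pi^k_j\ra\geq0\,.$$
\end{prop}

\pf The function $(1-\cos pz)/p^2$ is the Fourier transform of $\frac12(|z|-|x|)_+$, so $k_s\geq0$. It is bounded and uniformly continuous, because its Fourier transform is integrable.

Give each linear step its own parameter, and vary only the $j$-th one. Fix the forward and backward noises. Then $F(Y)=G(g_j,f_j)$, where $G$ is unchanged when the same constant is added to both arguments.

We use Gaussian interpolation. Let $Z$ be a centred Gaussian vector depending on $s$, and let $G$ be a function whose partial derivatives sum to zero. Then
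$$\frac d{ds}\E G(Z)=-\frac14\sum_{b,c}\frac{d}{ds}\E(Z_b-Z_c)^2\;\E\,\partial_b\partial_cG(Z)\,.$$
The increments of $g_j$ and those of $f_j$ are Brownian for every $s$, while
$$\frac d{ds}\E(g_j(x)-f_j(y))^2=\frac d{ds}\frac1{\pi}\int\frac{1-e^{-\Psi-s\Theta}\cos p(x-y)}{p^2}\,dp=2k_s(x-y)\,.$$
So only the mixed derivatives in $g_j$ and $f_j$ contribute, and they give the $j$-th term of the stated formula.

To justify this in infinite dimensions, replace $g_j$ and $f_j$ by their linear interpolations on a finite grid, extended by constants. Then let the grid fill $\R$. The $Y_i$ are Lipschitz functions on $\cC$ with deterministic constants. Their gradients are probability measures that converge weakly along this approximation. Dominated convergence therefore applies to the formula integrated in $s$.

For the same reasons, the partial derivatives are continuous in all the parameters. Summing over $j$ finishes the proof.
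\qed

\subsection{Collisions}
Let $K_0(x)=x$ and $K_j=PJ_jK_{j-1}$, so that $K_j$ is the response of $f_j$ to a tilt of $f_0$. Put $q_j=K_j'$ and $w_j=K_{j-1}-J_jK_{j-1}$. Then $q_0=1$ and $q_j=P(a_jw_j)$. Since $|K_j(x)-x|\leq j$, we have
\begin{equation}\label{Crude}
0\leq w_j\leq2j\,,\qquad 0\leq q_j\leq 4j+1\,.
\end{equation}
Fix $n\geq1$. For $j\leq n$ let $p_j=PJ^*_{j+1}P\cdots J_n^*P\delta_0$ be the gradient of $f_n(0)$ in $g_j$.

Replace $f_0$ by $f_0+\theta x$. By Proposition \ref{Burke}, $\E f_n(0)=n\,m(\theta)$. We differentiate twice at $\theta=0$. This is allowed because \eqref{Second} and \eqref{Crude} give deterministic bounds on the derivatives. The result is
\begin{equation}\label{SumRule}
\sum_{j=1}^n\E\Lambda_j=n\kappa\,,\qquad\Lambda_j:=\int p_j(x)\int_{-\infty}^xe^{-\int_y^xa_j}\,\omega(\zeta_j(y))\,w_j(y)^2\,dy\,dx\,.
\end{equation}
For $n=1$ we have $0<w_1\leq1$, and so $0<\kappa\leq\bar\omega$.

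\begin{prop}[Collision Bound]\label{Collision}
Fix $c>0$. Suppose that $\Psi-cNp^2\in\cK$, that the kernel of $P$ has first absolute moment at most $N^2/c$, and that $n\leq N^3/c$. Then, for $N\geq N_0(c,\beta)$,
$$\sum_{j=1}^n\E\la p_j,a_jw_j\ra\leq(1+\beta)^3n\,.$$
\end{prop}

\pf Below, $o(1)$ denotes deterministic quantities that tend to $0$ as $N\to\infty$, uniformly in all other variables. Let $r=N^{1/3}$, and let $G$ be the centred Gaussian density of variance $2cN$.

For $|d|\leq r$ and $|z|\leq N^{3/5}$ we have $G(z-d)=(1+o(1))G(z)$. The remaining values of $z$ carry a mass that is smaller than any power of $N$. Hence, for $0\leq H\leq N^{10}$ and $|d|\leq r$,
\begin{equation}\label{Harnack}
G*H(x+d)=(1+o(1))\,G*H(x)+o(1)\,.
\end{equation}
The operator $P$ contains convolution with $G$ as a factor, so \eqref{Harnack} applies to $q_{j-1}$. By \eqref{w} and \eqref{Crude}, for $|x-y|\leq r/2$,
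\begin{equation}\label{wq}
\frac{1-o(1)}{1+\beta}\,q_{j-1}(x)-o(1)\leq w_j(y)\leq(1+o(1))\,q_{j-1}(x)+o(1)\,.
\end{equation}

Next we average $\omega(\zeta_j)$. By \eqref{CM}, its integral over an interval of length $r/4$ is a $C\sqrt r$-Lipschitz function of the noises, in the Cameron-Martin norm. Gaussian concentration and a union bound give an event $\Omega$ with the following two properties. First, $\P(\Omega^c)$ is smaller than any power of $N$. Second, on $\Omega$, for all $j\leq n$, the average of $\omega(\zeta_j)$ over every interval of length $r/4$ in $[-N^{20},N^{20}]$ is $\bar\omega+o(1)$.

Put
$$H(x)=\int_0^\infty e^{-(1+\beta)z}\,\omega(\zeta_j(x-z))\,w_j(x-z)^2\,dz\,,$$
so that $\Lambda_j\geq\la p_j,H\ra$. The density $p_j$ is the convolution of $G$ with a probability measure. By \eqref{Harnack},
$$\Lambda_j\geq(1-o(1))\la p_j,H(\cdot+d)\ra-o(1)\qquad\mbox{for }0\leq d\leq r/4\,.$$
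Average over $d$, keep only $z\leq r/4$ in the definition of $H$, and use \eqref{wq}. On $\Omega$ this gives
$$\Lambda_j\geq\frac{\bar\omega-o(1)}{(1+\beta)^3}\int_{|x|\leq N^{19}}p_j(x)\,q_{j-1}(x)^2\,dx-o(1)\,.$$
The first absolute moment of $p_j$ is $O(N^5)$, and $q_{j-1}^2=O(N^6)$. So the region $|x|>N^{19}$ and the event $\Omega^c$ contribute $o(1)$ to $\E\la p_j,q_{j-1}^2\ra$. By \eqref{SumRule} and $\kappa\leq\bar\omega$,
$$\sum_{j=1}^n\E\la p_j,q_{j-1}^2\ra\leq\left((1+\beta)^3+o(1)\right)n\,.$$

Finally, \eqref{wq} gives $a_jw_j\leq(1+\beta+o(1))q_{j-1}+o(1)$. Since each $p_j$ is a probability density, the Cauchy-Schwarz inequality bounds the sum in the statement by $((1+\beta)^{5/2}+o(1))n$.
\qed

\section{Proof of the Theorems}

\subsection{Energy Solutions}
We decompose the $L^2$ space of white noise into Wiener chaoses. Let $\cS$ be the operator that multiplies the Fourier transform of a kernel of degree $k$ by $\psi(p_1)+\dots+\psi(p_k)$. Set $\|F\|^2_{\pm1}=\la F,(1+\cS)^{\pm1}F\ra$. By a polynomial we mean a polynomial in finitely many variables $u(\chi_i)$ with $\chi_i\in\sS$. Polynomials form a core for $\cS$.

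The first lemma is the It\^o trick of \cite{GuJa}.

\begin{lem}\label{ItoTrick}
Let $h$ be an energy solution. If $G\in L^2(\P)$ and $U_r=\E[G\,|\,u_r]$, then $\int_0^T\|U_r\|_1^2\,dr<\infty$. If $\psi\geq\gamma|p|^\alpha$ with $1<\alpha\leq2$, then there is $C=C(\alpha,\gamma)$ such that
\begin{equation}\label{ABounds}
\E|A^\epsilon_t(\phi)-A^\epsilon_s(\phi)|^2\leq C|t-s|^{2-1/\alpha}\|\phi\|^2\,,\qquad\E|A_t(\phi)-A^\epsilon_t(\phi)|^2\leq Ct\,\epsilon^{\alpha-1}\|\phi\|^2\,.
\end{equation}
\end{lem}

\pf Each $u(\chi)$ is a Brownian motion plus a process of zero quadratic variation. For a polynomial $F$, It\^o's formula therefore gives
\begin{equation}\label{Ito}
F(u_t)-F(u_s)=-\int_s^t\cS F(u_r)\,dr-\sum_i\int_s^t\partial_iF(u_r)\,dA_r(\chi_i')+\cM_t-\cM_s\,,
\end{equation}
where $\cM$ is a martingale with $\E\cM_t^2=2t\la F,\cS F\ra$.

Over a time $\tau$, the increments of $\partial_iF(u_r)$ have $L^2$ norm $O(\tau^b)$ for every $b<1/2$. Those of $A$ have norm $O(\tau^{(1+\eta)/2})$. So the integral against $A$ is a Young integral: its Riemann sums converge in $L^1$, with left or with right endpoints.

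Add to \eqref{Ito} its time reversal, given by (iv). The boundary terms and the Young integrals cancel. Hence, for step functions $r\mapsto F_r$ with polynomial values,
\begin{equation}\label{Trick}
\E\Big|\int_0^T\cS F_r(u_r)\,dr\Big|^2\leq C\int_0^T\la F_r,\cS F_r\ra\,dr\,.
\end{equation}
The first claim follows by duality.

Let $\tau=t-s$ and write $F=(\tau^{-1}+\cS)F'$. Then \eqref{Trick} also gives
$$\E\Big|\int_s^tF(u_r)\,dr\Big|^2\leq C\tau\la F,(\tau^{-1}+\cS)^{-1}F\ra\,.$$
The kernel of $\cQ_\epsilon(\phi;u)$ has Fourier transform $\frac12\hat\phi(p_1+p_2)\hat\rho_\epsilon(p_1)\hat\rho_\epsilon(p_2)$. We integrate first at fixed $p_1+p_2$. The two bounds in \eqref{ABounds} then reduce to
$$\int\frac{dp}{\tau^{-1}+\gamma|p|^\alpha}=C\tau^{1-1/\alpha}\qquad\mbox{and}\qquad\int\min(\epsilon^\alpha,|p|^{-\alpha})\,dp=C\epsilon^{\alpha-1}\,.$$
\qed

Let $\phi_R=R^{-1}\phi(\cdot/R)$, and assume $\psi\geq\gamma|p|^\alpha$ as in the lemma. The three terms that make up $\la\phi_R,h_1-h_0\ra$ satisfy
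\begin{equation}\label{Far}
\begin{gathered}
\E M_1(\phi_R)^2=\frac1\pi\int\frac{\psi(p)}{p^2}|\hat\phi(Rp)|^2dp\,,\qquad \E A_1(\phi_R)^2\leq \frac CR\,,\\
\E\Big(\int_0^1\la\psi(D)\phi_R,h_s\ra\,ds\Big)^2\leq\frac1{2\pi}\int\frac{\psi(p)^2}{p^2}|\hat\phi(Rp)|^2dp\,.
\end{gathered}
\end{equation}
All three tend to $0$ as $R\to\infty$, and the same holds at any fixed time.

The next argument, by truncation in the chaos degree, is of the kind used in \cite{GuPe2,GrPePo}.

\begin{lem}\label{Unique}
If $\psi$ is viscous, then energy solutions are unique in law, and $u$ is a stationary Markov process.
\end{lem}

\pf For a polynomial $F$ put $\cA^\epsilon F=-\sum_i\partial_iF\,\cQ_\epsilon(\chi_i';u)$. By \eqref{ABounds}, the term involving $A$ in \eqref{Ito} is the $L^1$ limit of $\int_s^t\cA^\epsilon F(u_r)\,dr$.

Let $F$ have degree $k$. The product formula for multiple integrals splits $\cA^\epsilon F$ into parts of degrees $k+1$, $k-1$ and $k-3$. As $\epsilon\to0$, the last part tends to the integral of a derivative, which is zero. The other two tend to $\cA_+F$ and $\cA_-F$, where $\cA_-=-\cA_+^*$. Up to a constant factor, the kernel of $\cA_+F$ is the symmetrization of
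$$k\,(p_1+p_2)\,\hat F(p_1+p_2,p_3,\dots,p_{k+1})\,.$$
Since $\psi\geq\nu p^2$,
\begin{equation}\label{Sector}
\|\cA_+F\|_{-1}^2\leq C\,(k+1)!\,k^2\int p_1^2\,|\hat F(p)|^2dp\int\frac{dq}{1+\nu q^2}\leq Ck^2\|F\|_1^2\,.
\end{equation}
The same bound gives convergence of $\cA^\epsilon F$ in $\|\cdot\|_{-1}$, by dominated convergence.

Let $G$ be a bounded function of $(u_r)_{r\leq s}$, and let $U_t=\E[G\,|\,u_t]$ for $t\geq s$. Multiply \eqref{Ito} by $G$ and take expectations. The chaos components of $U$ then solve
$$\partial_tU^k=-\cS U^k-\cA_+U^{k-1}-\cA_-U^{k+1}$$
in the norm $\|\cdot\|_{-1}$. By Lemma \ref{ItoTrick}, $\int_s^T\|U_r\|_1^2dr<\infty$.

Let $W$ be the difference of two solutions with this integrability and the same value at time $s$. In the energy identity for the components of degree at most $k$, all the terms involving $\cA_\pm$ cancel except one. By \eqref{Sector},
$$\sum_{l\leq k}\|W_t^l\|^2\leq Ck\int_s^t\left(\|W^k_r\|_1^2+\|W_r^{k+1}\|_1^2\right)dr\,.$$
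The integrals on the right are summable in $k$, so the right side tends to $0$ along a subsequence. Thus $W=0$.

It follows that $U_t$ is a fixed linear function of $U_s$, depending only on $t-s$. This proves the Markov property and determines the law of $u$. Finally, $u$ determines $h$. Indeed, $\la\phi-\phi_R,h_t-h_0\ra$ is a function of $u$, and it converges to $\la\phi,h_t-h_0\ra$ by \eqref{Far}.
\qed

\begin{lem}\label{Stability}
Let $\psi_n\to\psi$. Suppose that $h^n$ satisfies (i), (iii) and (iv) with exponent $\psi_n$, and with some process $A^n$ in place of $A$. Suppose that $A^n$ satisfies the moment bound in (ii) uniformly in $n$, and that
$$\lim_{\epsilon\to0}\limsup_{n\to\infty}\E\Big|A^n_t(\phi)-\int_0^t\cQ_\epsilon(\phi;u^n_s)\,ds\Big|^2=0\,.$$
Then $h^n$ is tight, and every limit point is an energy solution with exponent $\psi$. The variables $\la\phi,h^n_t\ra^2$ are uniformly integrable.
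\end{lem}

\pf The martingales are Brownian motions, and the other two terms in (iii) satisfy Kolmogorov's criterion. Tightness follows from Mitoma's theorem \cite{Mi}.

The linear term is the Wiener integral of a function that converges in $L^2$. Since $u^n_s$ is white noise, that function can be replaced by a Schwartz function with a uniformly small error. So the identities in (iii) and (iv) pass to the limit. So does the independence of the martingale increments from the past. Fatou's lemma gives (ii).

Finally, $\la\phi,h^n_t\ra$ is the sum of a variable bounded in $L^4$ and of the error in the last display. This gives uniform integrability.
\qed

\subsection{Convergence of the Chain}
From now on we replace $Q(f,B)$ in \eqref{DefChain} by $Q(f,B)(\cdot+\sigma^2)-m$. In law, this only translates the $f_j$ and adds constants to them. Propositions \ref{Interpolation} and \ref{Collision} apply with the corresponding translations. Let $v_j=g_j-f_{j-1}$.

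The following estimate is a second order Boltzmann-Gibbs principle in the sense of \cite{GoJa1}.

\begin{lem}\label{BG}
Suppose $\Psi\geq\nu_1p^2$ with $\nu_1\geq1$. There is $C=C(\beta)$ such that, for $n,\ell\geq1$,
\begin{align*}
\E\Big(\sum_{j=1}^n\la\phi,v_j\ra\Big)^2&\leq Cn\left(1+\sqrt{n/\nu_1}\right)\|\phi\|^2\,,\\
\E\Big(\sum_{j=1}^n\big(\la\phi,v_j\ra-\kappa\cQ_\ell(\phi;f_{j-1}')\big)\Big)^2&\leq Cn\Big(1+\frac{\ell+\log n}{\nu_1}\Big)\|\phi\|^2\,.
\end{align*}
\end{lem}

\pf By \eqref{CM}, the derivative of $v_1(0)$ with respect to either white noise at $y$ is at most $Ce^{-|y|}$. The Gaussian Poincar\'e inequality gives $\Var\la\phi,v_1\ra\leq C\|\phi\|^2$. This settles $n=1$. It also lets us replace $\la\phi,v_j\ra$ by its conditional expectation $F(f'_{j-1})$, at the cost of a martingale with variance at most $Cn\|\phi\|^2$. Here $F=\int\phi(x)\tau_x\Phi\,dx$, where $\Phi=\E[v_1(0)\,|\,f_0']$ and $\tau_x$ is translation.

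\emph{Reduction to the linear dynamics.} We follow Kipnis and Varadhan \cite{KiVa}. Let $T$ be the transition operator of the chain $f_j'$. Let $\Pi_\tau$ multiply the Fourier transforms of chaos kernels by $e^{-\tau|p|^2}$. Then $\|TX\|\leq\|\Pi_{\nu_1}X\|$ for all $X$.

Put $\lambda=1-1/n$, $X=(1-\lambda T)^{-1}F$ and $\mathcal E=\|X\|^2-\lambda\|TX\|^2$. Since $F=(X-TX)+TX/n$, the martingale decomposition gives
$$\E\Big(\sum_{j=1}^nF(f'_{j-1})\Big)^2\leq C\left(\|X\|^2+n(\|X\|^2-\|TX\|^2)\right)\leq Cn\,\mathcal E\,.$$
Also $\mathcal E\leq2\la F,X\ra$ and $\mathcal E\geq\la X,(1-\lambda\Pi_{2\nu_1})X\ra$. By the Cauchy-Schwarz inequality,
\begin{equation}\label{KV}
\E\Big(\sum_{j=1}^nF(f'_{j-1})\Big)^2\leq Cn\sum_{i\geq0}\lambda^i\la F,\Pi_{2i\nu_1}F\ra\,.
\end{equation}
This holds for any $F\in L^2$.

\emph{The first two chaoses.} Condition $\Phi$ on the noise in $[-R,R]$ and take differences. The Poincar\'e inequality gives $\Phi=\sum_{R\geq1}\Phi_R$, where $\Phi_R$ is centred, depends only on the noise in $[-R,R]$, and satisfies $\|\Phi_R\|\leq Ce^{-R}$. Hence the first two chaos kernels of $\Phi$ have bounded Lipschitz Fourier transforms.

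Give $f_0$ a drift $\theta$. By Proposition \ref{Burke}, the mean of $\Phi$ becomes
$$m(\theta)+\sigma^2\theta-m=\kappa\theta^2/2+O(\theta^3)\,.$$
We can also compute this mean by applying the Cameron-Martin formula to each $\Phi_R$. The resulting series converges uniformly for complex $|\theta|\leq1/2$. Its coefficient of $\theta^l$ is the integral of the $l$-th kernel of $\Phi$. So the two Fourier transforms take the values $0$ and $\kappa/2$ at the origin.

\emph{Decay in $\tau$.} Let $\tau\geq1$. By Plancherel's identity, a kernel $\Xi$ of degree $l$ contributes to $\la F,\Pi_\tau F\ra$ at most
$$l!\,\sup_p\left(|\hat\Xi(p)|^2e^{-\tau|p|^2/2}\right)(2\pi\tau)^{-(l-1)/2}\,\|\phi\|^2\,.$$
We drop the factor $\|\phi\|^2$ in what follows. The first chaos contributes at most $C/\tau$, and the second at most $C\tau^{-1/2}$. After subtracting $\kappa\cQ_\ell$, the second kernel is bounded by $C\min(1,\ell|p|)$, and it contributes at most $C\tau^{-1/2}\min(1,\ell^2/\tau)$.

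For the kernels of $\Phi_R$ we have $l!\sup|\hat\Xi|^2\leq(2R)^l\|\Phi_R\|^2$. If $\tau\geq R^2$, its chaoses of degree at least three therefore contribute at most $CR^3\|\Phi_R\|^2/\tau$. If $\tau<R^2$ the same bound holds, because finite range gives the bound $4R\|\Phi_R\|^2$. Summing square roots over $R$, all the chaoses of degree at least three contribute at most $C/\tau$.

The term $i=0$ in \eqref{KV} is at most $C\|\phi\|^2$ in both cases. Summing over $i\geq1$ gives the two estimates.
\qed

\noindent{\bf Proof of Proposition \ref{Viscous}}\quad Let $\psi$ be viscous, with Gaussian coefficient $\nu$. Set
\begin{equation}\label{Micro}
\delta=\kappa N^{-3}\,,\qquad\Psi(p)=\delta\,\psi(N^2p)\,,\qquad h^N_{j\delta}(x)=N^{-1}f_j(N^2x)\,.
\end{equation}
Between grid times, let $h^N$ first make the rescaled jump $v_j$, and then follow the linear equation with exponent $\psi$ for a time $\delta$. Let $A^N$ be the sum of the jumps. Then (i), (iii) and (iv) hold exactly, by Proposition \ref{Burke} and the reversibility of the linear equation.

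Apply Lemma \ref{BG} with test function $N^{-3}\phi(\cdot/N^2)$, with $\nu_1=\kappa\nu N$ and with $\ell=\epsilon N^2$. For grid times with $|t-s|\leq1$ it gives
$$\E|A^N_t(\phi)-A^N_s(\phi)|^2\leq C\left(N^{-1}|t-s|+|t-s|^{3/2}\right)\|\phi\|^2\leq C|t-s|^{4/3}\|\phi\|^2\,.$$
For a grid time $t$ in a bounded interval it gives
$$\E\Big|A^N_t(\phi)-\delta\sum_{j\delta<t}\cQ_\epsilon(\phi;u^N_{j\delta})\Big|^2\leq C\left(\epsilon+N^{-1}\right)\|\phi\|^2\,.$$
By the first bound, the largest jump tends to $0$, and the Riemann sum may be replaced by the integral. So the proof of Lemma \ref{Stability} applies, and limit points of $h^N$ are energy solutions. Lemma \ref{Unique} completes the proof.
\qed

In particular $h^N$ converges, together with its second moments, to a limit that does not depend on $\beta$.

\begin{lem}\label{ViscousComparison}
The inequalities \eqref{Rate}, \eqref{Slepian} and \eqref{TwoPoint} hold for the energy solutions when $\psi$ is viscous.
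\end{lem}

\pf Use the chain \eqref{Micro} with exponent $\psi+s(\psi'-\psi)$, and take $n_i=\lfloor t_i/\delta\rfloor$. In Proposition \ref{Interpolation} we have $C_{ik}\geq0$. The choice $F=(y_i-y_k)^2$ shows that
$$\frac d{ds}\E(Y_i-Y_k)^2=2\,\E C_{ik}\,.$$
Integrating in $s$ gives \eqref{Slepian} and \eqref{TwoPoint} for the chain. We then let $N\to\infty$.

Now let $\psi'-\psi=\nu p^2$. Then $\Theta=\delta\nu N^4p^2$, and convolution with $k_s$ equals $\delta\nu N^4P$. In the variables of the chain, the test function $\phi_i$ becomes $N^{-2}\phi_i(\cdot/N^2)$. Since $J^\circ$ and $P$ preserve positivity,
$$q^i_j\leq N^{-2}\|\phi_i\|_\infty\,a_jw_j\,,$$
where $w_j$ is the response to a tilt applied at level $n_i$. The density $P\pi_j^k$ is a mixture, over the endpoint at level $n_k$, of densities of the type $p_j$. By translation invariance and Proposition \ref{Collision}, for large $N$ and all $s\in[0,1]$,
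$$\E C_{ik}\leq\delta\nu N^2\,\|\phi_i\|_\infty\,(1+\beta)^3(n_k-n_i)\,.$$
The scaling of heights contributes a factor $N^{-2}$. Letting $N\to\infty$ and then $\beta\to0$, we obtain
\begin{equation}\label{GammaRate}
\Gamma_{ik}(\psi+\nu p^2)-\Gamma_{ik}(\psi)\leq2\nu\,(t_k-t_i)\,\|\phi_i\|_\infty\,.
\end{equation}
Together with \eqref{TwoPoint}, this is \eqref{Rate}.
\qed

\subsection{Proof of Theorem \ref{Main}}
Apply Lemma \ref{ViscousComparison} to $\psi+\nu p^2$ and $\psi+\nu'p^2$. Take for $F$ the real and imaginary parts of $\exp(i\sum_k\lambda_ky_k)$, with $\sum_k\lambda_k=0$. The characteristic functions of the differences $Y_i-Y_k$ are then Cauchy as $\nu\downarrow0$, locally uniformly in $\lambda$. So these differences converge jointly in law.

The variable $h_t(x)-\la\phi,h_t\ra$ is Gaussian. Its variance does not depend on $\nu$, and it is small when $\phi$ is concentrated near $x$. Since $h_0(0)=0$, the finite dimensional distributions of $h$ converge.

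Next apply \eqref{Slepian} to a smooth convex approximation of $(|y_i-y_k|-M)_+^2$. For $\nu\leq1$, its expectation is at most the value at $\nu=1$. Hence the variables $(Y_i-Y_k)^2$ are uniformly integrable, and
\begin{equation}\label{Conv}
\E^{\psi+\nu p^2}F\to\E^\psi F\quad\mbox{for every admissible }F\,.
\end{equation}
This proves \eqref{Rate}, and it extends \eqref{GammaRate} to all $\psi\in\cK$.
\newline

\emph{Parts (b) and (c).} Let $\psi_n\to\psi$. For fixed $\nu>0$, the bounds \eqref{ABounds} hold uniformly for the exponents $\psi_n+\nu p^2$. By Lemmas \ref{Stability} and \ref{Unique}, the corresponding solutions converge to the one with exponent $\psi+\nu p^2$. Since \eqref{Rate} is uniform in $\psi$, we may let $\nu\downarrow0$. The scaling rule holds for viscous exponents by uniqueness, and it passes to the limit.

If $\psi\geq\gamma|p|^\alpha$, then \eqref{ABounds} holds uniformly in $\nu$ for the exponents $\psi+\nu p^2$. Lemma \ref{Stability} gives (c).
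\newline

\emph{Part (d).} By \eqref{Scaling}, the solution with exponent $\frac12L^{-1/2}p^2$ is
$$L^{-1/2}\left(\cH(L^{3/2}t,Lx)+L^{3/2}t/24\right)\,.$$
Theorem 1.8 of \cite{Wu} concerns continuous initial profiles bounded above by $C(1+|x|)$. It states that the 1:2:3 rescaled Cole-Hopf solution converges in law, locally uniformly on $(0,\infty)\times\R$, to the KPZ fixed point with that profile. The rescaled initial profile here is Brownian for every $L$, so we may condition on it. The limit is $\fh_{t/2}(x/2)$.
\newline

\emph{Part (a).} Only the Markov property needs an argument. Let $T^\nu_t$ be the semigroup of $u$ for the exponent $\psi+\nu p^2$. We know that $T^\nu_t$ converges weakly, and it suffices to show that it converges strongly. Multi-time expectations are then iterated products of strongly convergent contractions. By density, it is enough to show that $\{T^\nu_tF:0<\nu\leq1\}$ is relatively compact in $L^2$ when $F=e^{iu(\chi)}$ and $\chi\in C_c^\infty$.

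Consider the rescaled chain up to the grid time $\delta\lfloor t/\delta\rfloor$, which we also call $t$. Let $\mathbf J(y,\cdot)$ be the gradient of $h^N_t(y)$ in $h^N_0$. It is a probability measure. By attractiveness, $\mathbf J(y,(x,\infty))$ increases from $0$ to $1$ as a function of $y$. The derivative of $u^N_t(\chi)$ with respect to $u_0^N(x)$ is
$$Z^\chi(x)=-\int\chi'(y)\,\mathbf J(y,(x,\infty))\,dy\,.$$
So $Z^\chi$ has total variation at most $\|\chi'\|_{L^1}$, and $|Z^\chi|\leq Z^{|\chi|}\leq\|\chi\|_\infty$. By translation invariance, $\E Z^\chi=\chi*\mathsf s$ for a probability measure $\mathsf s=\mathsf s^{N,\nu}$.

We claim that these measures are tight, uniformly in $\nu\leq1$ once $N$ is large. Gaussian integration by parts gives, for any $\tilde\chi\in C_c^\infty$,
$$\E\left(u_t^N(\tilde\chi)-u_0^N(\tilde\chi)\right)^2=\int\|\tilde\chi(\cdot-y)-\tilde\chi\|^2\,\mathsf s(dy)\,.$$
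Take $\tilde\chi=R^{-1/2}\chi_0(\cdot/R)$. Here $\chi_0$ is supported in $[-1,1]$, and $\chi_0'$ is a nonzero difference of two smooth probability densities. The right side is at least $2\|\chi_0\|^2\,\mathsf s(|y|>2R)$. As $N\to\infty$, the left side converges to its value for the energy solution. For $\nu=1$ this value tends to $0$ as $R\to\infty$, by (iii) and \eqref{ABounds}. For other $\nu\leq1$ it differs by $O(R^{-2})$, by \eqref{Rate}. This proves the claim.

Let $W=\E[F(u^N_t)\,|\,u^N_0]$. Its gradient is $\E[iFZ^\chi\,|\,u_0^N]$, and the gradient has mean square norm at most $\|\chi\|_\infty\|\chi\|_{L^1}$. Let $\bar W$ be the conditional expectation of $W$ given the integrals of $u_0^N$ over the cells of a grid of mesh $\epsilon$ in $[-R,R]$. The Gaussian Poincar\'e inequality gives
$$\|W-\bar W\|^2\leq\epsilon\,\|\chi'\|_{L^1}^2+\|\chi\|_\infty\int_{|x|>R}(|\chi|*\mathsf s)(x)\,dx\,.$$
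The functions $\bar W$ lie in a fixed ball of a finite dimensional Gaussian Sobolev space, and this ball is compact in $L^2$. The distance to a compact set is weakly lower semicontinuous, and $W\to T^\nu_tF$ weakly. So the $T^\nu_tF$ lie uniformly close to a compact set when $\epsilon$ is small and $R$ is large. Hence they are relatively compact.
\qed

\subsection{Proof of Theorem \ref{Fractional}}
The scaling \eqref{Scaling} replaces $\gamma$ by $\gamma L^{3/2-\alpha}$. All the statements of convergence and invariance follow from (b) of Theorem \ref{Main}. Limits of Gaussian laws are Gaussian, while $h_1^0(0)$ is a multiple of a Baik-Rains variable. So $h^\psi$ is not Gaussian when $\alpha<3/2$.

Let $\alpha=3/2$, and let $\phi\in C_c^\infty$ be a probability density. For $\gamma>0$, (c) of Theorem \ref{Main} and \eqref{Far} give
$$\lim_{R\to\infty}R^{1/2}\,\E\la\phi_R,h_1-h_0\ra^2=\frac\gamma\pi\int|p|^{-1/2}|\hat\phi(p)|^2\,dp\,.$$
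This also holds for $\gamma=0$. Indeed, the second moment is then $O(1/R)$, by \eqref{Rate} and by \eqref{Far} for the exponent $p^2$. Hence the law determines $\gamma$.
\qed

\subsection{Proof of Theorem \ref{Comparison}}
Apply Lemma \ref{ViscousComparison} to $\psi+\nu p^2$ and $\psi'+\nu p^2$, and let $\nu\downarrow0$ using \eqref{Conv}. If $\phi$ concentrates at $x$, then $\la\phi,h_t\ra\to h_t(x)$ in $L^2$. So both inequalities extend to point masses.
\qed

\subsection{Proof of Theorem \ref{Monotone}}
By \eqref{Scaling}, the variable $t^{-1/3}(\cH(t,t^{2/3}x)+t/24)$ has the law of $h_1(x)$ for the exponent $\nu p^2$, where $\nu=\frac12t^{-1/3}$. Apply \eqref{Slepian} to $F=g(y_2-y_1)$, with point masses at the space-time points $(0,0)$ and $(x,1)$. This proves the first claim for convex $g$ with bounded second derivative. By smoothing and monotone approximation, it holds for all convex $g$.

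Let $v_\nu(x)=\E^{\nu p^2}h_1(x)^2$. This is the variance of $h_1(x)$, since the mean is zero. Put $d=v_\nu-v_0$, which is nonnegative by the first claim. By translation invariance and \eqref{GammaRate},
$$\iint\phi_1(y)\,\phi_2(x)\,d(x-y)\,dx\,dy\leq2\nu\,\|\phi_1\|_\infty\,.$$
Let $\phi_2$ concentrate at $0$, and let $\phi_1$ approach the uniform density on $[-R,R]$. Letting $R\to\infty$, we obtain
$$\int d(x)\,dx\leq2\nu=t^{-1/3}\,.$$

By \eqref{BQS}, $v_\nu$ is even, convex and $1$-Lipschitz, and so is its limit $v_0$. Both have slopes in $[0,1]$ on the positive half-line, so $d$ is $1$-Lipschitz. Hence $d(0)^2\leq\int d\leq t^{-1/3}$. Finally, scaling and \eqref{BQS} give
$$\Var\cH(t,0)=t^{2/3}\left(c_1+d(0)\right)\,,\qquad \mathsf D(t)=t^{1/3}\int\left(v_\nu(x)-|x|\right)dx=t^{1/3}\Big(c_2+\int d\Big)\,,$$
and the stated bounds follow.
\qed

\end{document}
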